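\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lem}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{cor}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Hasse--Weil bound for linear codes\\ of small Singleton defect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Singleton defect of an $[n,k,d]$ code over $\F_q$ is $n-k+1-d$.
Codes of defect zero are the MDS codes, and a curve of genus $g$ gives
codes of defect at most $g$. We prove a converse. If $q$ is large, the
dimension and distance are not too small, and $g$ is at most a small
power of $q$, then every linear code of defect $g$ and length at least
$q$ is, apart from $O((g+1)^3)$ coordinates, a subcode of an algebraic
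geometry code of genus at most $g$. Hence
$n\le q+1+g\lfloor2\sqrt q\rfloor$. For fixed $g$, the maximum length
equals the maximum number of rational points on a curve of genus $g$.
This determines the best minimum distance of linear codes, and of codes
with complementary duals, in a range of lengths beyond the MDS range.
\end{abstract}

\section{Introduction}

A linear code $C$ is an {\it LCD code} if $C\cap C^\perp=\{0\}$
\cite{Massey}. The basic question about these codes is how large their
minimum distance can be. Jin \cite{Jin} and Chen and Liu \cite{CL}
obtained LCD MDS codes from generalized Reed--Solomon codes. Carlet,
Mesnager, Tang, Qi and Pellikaan \cite{CMTQP} then proved that for $q>3$
every linear code is monomially equivalent to an LCD code. This answers
the question for $n\le q+1$, and for larger $n$ identifies it with the
same question for all linear codes.

The {\it Singleton defect} of an $[n,k,d]$ code is $n-k+1-d$. So one asks
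how long a code of dimension $k$ and defect at most $g$ can be. For $g=0$
this is the subject of the MDS conjecture. It was proved for prime fields
by Ball \cite{Ball}, and proofs for the other fields are given in the
recent preprints \cite{CH,Five,Lin}. For the classification of MDS codes
of length $q+1$, see \cite{HD,Two}.

Much less is known for $g\ge1$. Let $N_q(g)$ be the maximum number of
rational points on a curve of genus $g$ over $\F_q$. Algebraic geometry
codes of defect at most $g$ reach the length $N_q(g)$, and the
Hasse--Weil--Serre bound says that
$N_q(g)\le q+1+g\lfloor2\sqrt q\rfloor$. The general upper bound for
linear codes is
\begin{equation}\label{old}
n\le (g+1)(q+1)+k-2 ;
\end{equation}
see \cite{FW}, and \cite{dB,DL,AZ} for refinements. For {\it near-MDS}
codes, where both $C$ and $C^\perp$ have defect one, the bound is about
$2q+k$. It is an old question whether such codes can be substantially
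longer than elliptic codes \cite{DL,LR}. Sharper results, such as those
in \cite{DH}, assume that the code comes from a curve.

We show that in large dimension the code has to come from a curve.

\begin{Theorem}\label{main}
For every $0<\eps<1$ there is $c>0$ such that the following statements
hold for all sufficiently large prime powers $q$. In $(1)$ and $(2)$, $C$
is any linear $[n,k,d]$ code over $\F_q$ of defect at most $g$, where
\begin{equation}\label{hyp}
k\ge q^{\eps},\qquad d\ge q^{1-c},\qquad g\le q^{c}.
\end{equation}
\begin{itemize}
\item[$(1)$] (Theorem \ref{structure}) Let $n\ge q$. After deleting at
most $K_0(g+1)^3$ coordinates, $C$ is a subcode of codimension at most
$g-\gamma$ in an algebraic geometry code of some genus $\gamma\le g$.
Here $K_0$ is an absolute constant. If $\gamma=g$, no deletion is needed.
\item[$(2)$] (Theorem \ref{weil}) $n\le q+1+g\lfloor2\sqrt q\rfloor$.
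\item[$(3)$] (Theorem \ref{exact}) Let $g\ge1$, let $q$ be large also in
terms of $g$, and let $q^\eps\le k\le q-q^{1-c}$. The maximum length of a
linear code of dimension $k$ and defect at most $g$ is $N_q(g)$. For
$N_q(g-1)<n\le N_q(g)$, the largest minimum distance of an $[n,k]$ LCD
code is $n-k+1-g$.
\item[$(4)$] (Theorem \ref{nmds}) A near-MDS code with
$\min(k,n-k)\ge q^\eps$ has $n\le N_q(1)$. It is an elliptic code if
$n>q+1+8K_0$.
\end{itemize}
\end{Theorem}

A few comments are in order. Parts (1)--(3) assume nothing about the dual
code, and there is no restriction on the characteristic. Some lower bounds
on $k$ and $d$ are necessary: (\ref{old}) is attained for $k=2$, and
ovoids give $[q^2+1,q^2-3,4]$ codes of defect one. For codes of length
$2q$ and rate $1/2$, part (2) shows that the defect exceeds a fixed power
of $q$, whereas (\ref{old}) allows defect one. We do not compute $c$ or
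the threshold for $q$. The new content is the case $g\ge1$, and the proof
does not use the MDS conjecture.

The proof has four stages. First, the codes of small dimension obtained by
shortening $C$ have their columns in few sets of $q^{1+o(1)}$ points.
Second, a counting argument shows that many different shortenings have
almost the same columns, in the same order. Third, these coincidences give
functions whose multiplication almost preserves a subcode, and such
functions define a curve. Finally, character sums give a codeword all of
whose zeros on the curve are coordinates, which bounds the genus.

Several tools are borrowed. The first stage is a container statement in
the sense of \cite{BMS,ST}; containers were applied to planar arcs in
\cite{RW}. Our proof of it uses conditioning to remove correlations, as
in \cite{RT}, and an elementary form of the spread argument of
\cite{FKNP}. Lemma \ref{mult} is in the spirit of the
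Burchnall--Chaundy theorem on commuting operators \cite{BC}.
Lemma \ref{kron} is a weak form of the determinantal description of
secant varieties \cite{Ravi}. Character sums were used to count split
polynomials in coding theory by Cheng and Wan \cite{CW}.

Section \ref{prelim} fixes notation and collects facts about codes and
curves. Section \ref{sec-main} carries out the four stages and proves
Theorem \ref{main}.

\section{Preliminaries}\label{prelim}

Write $\F=\F_q$. We regard the coordinates of a code $C$ as linear
functionals on $C$. For a set $A$ of coordinates, $C(-A)$ is the subcode
of words vanishing on $A$. A {\it point} of $\F^r$ is a one-dimensional
subspace, and the {\it position} of a nonzero vector is the point it spans.

The {\it nullity} of a list of vectors is its length minus its rank, and a
{\it circuit} is a minimal dependent sublist. Given $g$, a list of at
least $r+g$ vectors in an $r$-dimensional space is {\it admissible} if no
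hyperplane contains $r+g$ of them. Thus $C$ has defect at most $g$ when
every nonzero word has fewer than $k+g$ zeros. For the long codes
considered below, the coordinates outside $A$ then form an admissible list
of functionals on $C(-A)$ whenever $|A|<k$.

\begin{lem}\label{null}
In an admissible list, a sublist that does not span has nullity at most
$g$. If $j(g+1)<r$, the union of the circuits of length at most $j$ has at
most $jg$ members.
\end{lem}
\begin{proof}
A non-spanning sublist of larger nullity can be completed to at least
$r+g$ vectors in a hyperplane. For the second statement, add such circuits
one at a time. Each circuit with a new member raises the nullity, and
$g+1$ of them do not span.
\end{proof}

We argue along a sequence of codes with $q\to\infty$. A quantity is
{\it small} if it is at most $q^{o(1)}$, and {\it negligible} if it is at
most $q^{-a}$ for some fixed $a>0$. Polynomials in small quantities are
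small, and a small multiple of a negligible quantity is negligible.
Bounds for a family of objects are always uniform over the family.
The phrase ``$q^{1-o(1)}$ elements'' means at least that many. Until
Subsection \ref{final}, $\eps$ is fixed, $\delta=\eps/100$, and $C$ has
defect at most $g$, with
\begin{equation}\label{standing}
k\ge q^\eps,\qquad d\ge q^{1-o(1)},\qquad g\text{ small},\qquad n\le2q .
\end{equation}

For curves we refer to \cite{Sti,Ros}. Let $X$ be a smooth projective
geometrically irreducible curve of genus $\gamma$ over $\F$. Its class
number $h_X$ is at most $q^{2\gamma}$. The {\it zero divisor} of a nonzero
$f\in L(D)$ is $(f)+D$. A geometric point $Q$ gives a functional $\ev_Q$
on $L(D)\otimes\overline\F$, defined up to a scalar, with kernel $L(D-Q)$.
An {\it algebraic geometry code} is the image of $L(D)$ under
$(\ev_{P_1},\dots,\ev_{P_n})$, for distinct rational points $P_i$ and any
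choice of the scalars.

A point $Q$ is a {\it base point} of $V\subseteq L(D)$ if $\ev_Q$ vanishes
on $V$. Every nonzero finite-dimensional $V\subseteq\F(X)$ lies without
base points in $L(D)$ for a unique $D$. We call $D$ the {\it divisor} and
$\deg D$ the {\it degree} of $V$. A functional $\lambda$ on $V$
{\it lies on $X$ at $Q$} if it is a nonzero multiple of $\ev_Q$ for this
$D$. Equivalently, for some (and then every) $v\in V$ with
$\lambda(v)\ne0$,
\begin{equation}\label{on}
\lambda(w)/\lambda(v)=(w/v)(Q)\quad\text{for all }w\in V .
\end{equation}

\begin{lem}\label{genpos}
Let $V\subseteq L(D)$ have codimension $\kappa$, and let
$\deg D\ge2\gamma+j(\kappa+1)$. Consider the effective divisors over
$\overline\F$ of degree at most $j$ that fail to impose independent
conditions on $V$ and are minimal with this property. The union of their
supports has at most $j\kappa$ points.
\end{lem}
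\begin{proof}
Each such divisor $Q$ gives a functional on $L(D)/L(D-Q)$ that kills $V$.
By minimality it has a nonzero component at every point of $Q$. Suppose
that there are $\kappa+1$ such divisors, each containing a point outside
the earlier ones. Their sum imposes independent conditions on $L(D)$ by
Riemann--Roch. So the $\kappa+1$ functionals are independent, which is
impossible.
\end{proof}

In particular, if $V$ has no base point, then outside a set of at most
$2\kappa$ points $P$, the space $V\cap L(D-P)$ has no base point in
$L(D-P)$, and $V$ separates $P$ from all other points.

For a line bundle $\cL$, the {\it height} of a functional $\lambda$ on
$H^0(\cL)$ is the least degree of an effective divisor $Q$ over $\F$ such
that $\lambda$ kills $H^0(\cL(-Q))$.

\begin{lem}\label{kron}
Let $\deg\cL_1=m$ and $\deg\cL_2\ge m+2\gamma$. If a functional $\lambda$
on $H^0(\cL_1\cL_2)$ has height at least $m$, then the bilinear form
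$\lambda(f_1f_2)$ on $H^0(\cL_1)\times H^0(\cL_2)$ has rank at least
$m-\gamma$.
\end{lem}
\begin{proof}
Otherwise its left kernel has dimension at least two, and so the base
divisor $Q$ of this kernel has degree less than $m$. Over $\overline\F$
choose two elements of the kernel that generate $\mathcal M=\cL_1(-Q)$.
They give an exact sequence
$0\to\cL_2\mathcal M^{-1}\to\cL_2^{\oplus2}\to\cL_2\mathcal M\to0$.
As $H^1(\cL_2\mathcal M^{-1})=0$, the functional $\lambda$ kills
$H^0(\cL_1\cL_2(-Q))$, a contradiction.
\end{proof}

Finally, let $\chi$ be a ray class character with modulus $\mathfrak m$
that is nontrivial on the classes of degree zero. We normalize it to be
$1$ on a fixed class of degree one, and put $\chi=0$ on $\mathfrak m$.
Weil's theorem \cite[Chapter 9]{Ros} gives
\begin{equation}\label{charsum}
\Big|\sum_{P\in X(\F)}\chi(P)\Big|\le(2\gamma+\deg\mathfrak m)\sqrt q .
\end{equation}
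Given a small $\Delta\ge\gamma$, call a set of $q^{1-o(1)}$ rational
points {\it uniform} if every such $\chi$ with
$\deg\mathfrak m\le\Delta^3$ has negligible average on it. By
(\ref{charsum}), a set that misses only a negligible proportion of $X(\F)$
is uniform. There are at most $\exp(q^{o(1)})$ characters to consider. So
by Hoeffding's inequality such a set also has uniform subsets of any
prescribed size $q^{1-o(1)}$.

\section{Long codes and algebraic curves}\label{sec-main}

\subsection{Containers for admissible lists}

In this subsection $r$ is small and $r\ge(g+1)^2\log q$.

\begin{lem}\label{local}
Fix $0<\eta<1/4$ and put $m=\lceil q^\eta\rceil$. Let $\nu,\mu$ be
rational-valued probability measures on $\F^r$ with $\mu(0)=0$. Suppose
that $\nu(H)\le q^{-1+o(1)}$ and that $\mu(H)$ is negligible, for all
hyperplanes $H$. Suppose also that $m$ samples from $\nu$ and $m$ samples
from $\mu$, all independent, form an admissible list with probability at
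least $1/2$. Then some set of at most $q^{1+\eta}$ points has
$\mu$-measure at least $2q^{-\eta}$.
\end{lem}
\begin{proof}
Put $\ell=\lceil4/\eta\rceil$. Draw $a_1,\dots,a_{r-2}$ from $\nu$ and
$z_1$ from $\mu$, and let
$$
J=\langle a_1,\dots,a_{r-2},z_1\rangle\setminus
\langle a_1,\dots,a_{r-2}\rangle .
$$
Keep only the outcomes where these vectors are linearly independent and
$\mu(J)\ge1/(4q)$. They have probability at least $2/3$, because there are
$q+1$ possibilities for $J$ given the $a_i$. Draw $z_2,\dots,z_{g+2}$
independently from $\mu$ conditioned on $J$. This gives a measure
$\mathbf P$, of mass at least $2/3$, on lists of $r+g$ vectors in a
hyperplane. It is symmetric in the $z_i$.

We claim that there is a small $K$ with the following property.
\begin{quote}
$(*)$ The marginal of $\mathbf P$ on any $i$ entries, at a value of
nullity $j$, is at most $K^iq^j$ times the corresponding product of $\nu$
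and $\mu$.
\end{quote}
Suppose that the entries include $u\ge1$ of the $z$'s; the case $u=0$ is
clear. The law of these $z$'s together with all the $a$'s has density at
most $(4q)^{u-1}$, and is supported on lists of nullity $u-1$. Expose the
unspecified $a$'s in turn. Then $u-1-j$ of them must fall in a proper
subspace spanned by earlier vectors. Under the product measure this has
probability at most $(r\max_H\nu(H))^{u-1-j}$, which proves $(*)$.

Suppose that the lists with no circuit of length at most $\ell$ have mass
at least $1/3$. Choose a {\it witness} in each: a circuit of length at
most $\ell(g+1)$ if there is one, and otherwise the whole list. Any $i$
vectors of a witness have nullity at most $i/\ell$. An admissible list
cannot contain $g+1$ disjoint witnesses, by Lemma \ref{null} and
$\ell(g+1)^2<r$.

Represent $\nu$ and $\mu$ as images of the uniform measures on two
disjoint sets of size $M$. For fixed $q$ we shall let $M\to\infty$. Lift
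each vector of the witness to a random preimage, and condition on the
lifts being distinct. By $(*)$ we obtain a random set $\mathcal W$ of size
at most $r+g$ such that
$$
\Pr(I\subseteq\mathcal W)\le p^{|I|}\ \text{ for all }I,\qquad
p=q^{1/\ell+o(1)}/M .
$$
Let $U$ contain each of the $2M$ elements independently with probability
$\tau=q^{2/\ell}/M$. The variable
$\sum_{w\subseteq U}\Pr(\mathcal W=w)\tau^{-|w|}$ has mean $1$. If
$\mathcal W'$ is an independent copy of $\mathcal W$, its second moment is
$$
\mathbb E\,\tau^{-|\mathcal W\cap\mathcal W'|}
\le\mathbb E\sum_{I\subseteq\mathcal W}(p/\tau)^{|I|}\le(1+p/\tau)^{r+g}.
$$
Hence $U$ contains a witness except with negligible probability. Letting
$M\to\infty$, the same holds for $\lceil2q^{2/\ell}\rceil$ independent
samples from each measure. Our $2m$ samples contain $g+1$ disjoint batches
of this kind, which contradicts the hypothesis.

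Thus lists with a circuit of length at most $\ell$ have mass at least
$1/3$. Some fixed set of at most $\ell$ entries therefore forms a circuit
with mass at least $q^{-o(1)}$. It contains two of the $z$'s, say $z$ and
$z'$. Let $B$ be the list of its other entries. Given all entries except
$z'$, the probability that $z'$ completes the circuit is at most
$4q\,\mu(\langle B,z\rangle\setminus\langle B\rangle)$. So for some small
$K'$ the event $z\in Z_B$, where
$$
Z_B=\{z:\ \mu(\langle B,z\rangle\setminus\langle B\rangle)\ge1/(K'q)\},
$$
occurs with $(B,z)$ linearly independent on a set of mass at least
$q^{-o(1)}$. By $(*)$ with $j=0$, we get
$\mathbb E\,\mu(Z_B)\ge q^{-o(1)}$ when $B$ has the product law.

Take $\ell$ independent copies $B_1,\dots,B_\ell$ and put
$Z=\bigcap Z_{B_i}$. By Jensen's inequality,
$\mathbb E\,\mu(Z)\ge q^{-o(1)}$. The union of the lists $B_i$ is linearly
dependent with negligible probability. Fix a linearly independent choice
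with $\mu(Z)\ge q^{-o(1)}$. The image of $Z$ modulo each
$\langle B_i\rangle$ has at most $K'q^2$ elements. Write
$\F^r=U_0\oplus\bigoplus_i\langle B_i\rangle$. Each summand survives in at
least $\ell-1$ of these quotients, so Shearer's projection inequality
\cite{CGFS} gives $|Z|^{\ell-1}\le(K'q^2)^\ell$. Since $Z$ is invariant
under $\F^*$, it has at most $q^{1+2/(\ell-1)+o(1)}\le q^{1+\eta}$
positions.
\end{proof}

\begin{prop}\label{container}
Let $q^{1-o(1)}\le N\le2q$. There is a small $L$ with the following
property. In any finite family of admissible lists of length $N$ in
$\F^r$, repetitions allowed, a proportion at least $e^{-L}$ have all their
positions in one set of at most $Lq$ points.
\end{prop}
\begin{proof}
Fix $\eta$ and $m$ as in Lemma \ref{local}. Suppose that at least $m^3$
nonzero entries are marked in each list. We claim that, in a proportion at
least $e^{-m^4}$ of the lists, one set of at most $q^{1+\eta}$ points
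covers a fraction at least $q^{-\eta}$ of the marked entries.

Choose a list at random. Given the list, let $\xi_1,\xi_2,\dots$ be
independent pairs, each consisting of the vectors at a random entry and at
a random marked entry. The entropies
$H_j=H(\xi_{j+1}\mid\xi_1,\dots,\xi_j)$ are nonincreasing and
$H_0\le2r\log q$. So $H_j-H_{j+2m}\le2r\log q/m^2$ for some $j\le2m^3$.
Condition on $\xi_1,\dots,\xi_j$. The expected relative entropy of the law
of the next $2m$ pairs with respect to the product of its marginals is
$$
\sum_{0\le i<2m}(H_j-H_{j+i})\le4r\log q/m=o(1).
$$
By Pinsker's inequality, some value of $(\xi_1,\dots,\xi_j)$ with
probability at least $q^{-2rj}/2$ makes these two laws differ by $o(1)$ in
total variation.

Given this value, let $\nu,\mu$ be the laws of the two components of
$\xi_{j+1}$. Then $\nu(H)\le(r+g)/N$ and $\mu(H)\le(r+g)/m^3$ for every
hyperplane $H$. The first components of $m$ pairs and the second
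components of $m$ other pairs come from distinct entries with probability
$1-o(1)$, and are then admissible. Lemma \ref{local} gives a set of at
most $q^{1+\eta}$ points with $\mu$-measure at least $2q^{-\eta}$. With
conditional probability at least $q^{-\eta}$, it covers a fraction at
least $q^{-\eta}$ of the marked entries. The claim follows.

Now iterate, marking the nonzero entries not yet covered. If at least half
of the remaining lists have fewer than $m^3$ marked entries, keep those
with the most frequent list of marked vectors, add their positions, and
stop. Otherwise apply the claim to the lists with at least $m^3$ marked
entries. There are $O(q^\eta\log q)$ rounds. We keep a proportion at least
$\exp(-q^{6\eta})$ and use at most $q^{1+3\eta}$ points. For each fixed
$\eta$ this holds for all large $q$, uniformly in the family, so we may
let $\eta\to0$ slowly.
\end{proof}

\subsection{Coincidences between shortened codes}

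Put $r=\lceil(g+1)^2\log q\rceil$. If $|A|=k-r$, then $C(-A)$ has
dimension $r'\in[r,r+g]$. Choose a basis and regard it as a map
$\varphi_A$ from the coordinates to $\F^{r'}$. Its values outside $A$ form
an admissible list. In the same way we regard any element of $C^{r'}$ as a
vector-valued map. Fix a small integer $h\ge L+r^3$, where $L$ is given by
Proposition \ref{container} for $N=n-k+r$ and all these $r'$.

Consider pairs $(A,S)$ with $|A|=k-r$, $S\subseteq A$ and $|S|=3h$. Call
the pair {\it linked} if there is $\Phi\in C(-(A\setminus S))^{r'}$, not
identically zero on $S$, such that
\begin{equation}\label{link}
\Phi(x)\in\F\,\varphi_A(x)\quad\text{for all but at most $q^{1-\delta}$
coordinates }x .
\end{equation}
For a Reed--Solomon code one obtains such a $\Phi$ by multiplying
$\varphi_A$ by a rational function with poles in $S$. The next proposition
is the central step of the paper.

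\begin{prop}\label{linked}
All but a proportion at most $q^{-\delta h}$ of the pairs $(A,S)$ are
linked.
\end{prop}
\begin{proof}
Suppose not. By Proposition \ref{container}, there is a family
$\mathcal F$ of unlinked pairs, of proportion at least
$q^{-\delta h-o(h)}$ among all pairs, for which $r'$ is constant and all
positions of all $\varphi_A$ lie in one set $Z$ with $|Z|\le q^{1+o(1)}$.
Put $\eta=\eps/8$, $\theta=\eps/64$ and $t=\lceil20/\eps\rceil$.

\smallskip
{\it Step 1. If $|B|=k-r-3h$, then a subspace of $C(-B)^{r'}$ of dimension
at most $4h$ contains $\varphi_{B\cup S}$ for at most $q^{\eta h}$ sets
$S$ with $(B\cup S,S)\in\mathcal F$.}

A nonzero word of $C(-B)$ has fewer than $4h$ zeros outside $B$, so each
map arises from at most $2^{4h}$ sets $S$. If the assertion fails, the
subspace contains a set $\mathcal S$ of at least $q^{\eta h-o(h)}$ such
maps. Choose a subspace $\Lambda$ of it that maximizes
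$|\mathcal S\cap\Lambda|q^{-\theta\dim\Lambda}$, and put
$\mathcal S'=\mathcal S\cap\Lambda$. Then
$|\mathcal S'|\ge q^{\eta h/2-o(h)}$, and a subspace of codimension $j$ in
$\Lambda$ contains a proportion at most $q^{-\theta j}$ of $\mathcal S'$.

Let $\Lambda(x)\subseteq\F^{r'}$ be the image of $\Lambda$ at $x$, and let
$M$ be the set of $x$ with $\dim\Lambda(x)\ge2$. Let $x\in M$ and let
$\varphi\in\mathcal S'$ be random. Then $\varphi(x)=0$ with negligible
probability, and $\varphi(x)$ has any given position with probability at
most $q^{-\theta(\dim\Lambda(x)-1)}$. Since the position lies in $Z$, we
have $\dim\Lambda(x)=O(1/\theta)<r'$.

If $M$ is not empty, choose $x,x'\in M$ and
$\varphi,\varphi'\in\mathcal S'$ independently. By Cauchy--Schwarz,
$\varphi(x)$ and $\varphi'(x')$ are nonzero and have the same position
with probability at least $1/(2|Z|)$. Given $x$ and $\varphi'$, fewer than
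$4h$ choices of $x'$ put $\varphi'(x')$ in the proper subspace
$\Lambda(x)$. So the same probability is at most $4hq^{-\theta}/|M|$.
Hence $|M|\le q^{1-\theta+o(1)}$.

Take $\varphi_A\in\mathcal S'$, with $A=B\cup S$ and
$(A,S)\in\mathcal F$. At most $q^{r'^2}=q^{o(h)}$ members of $\mathcal S'$
vanish on $S$. Let $\Phi$ be one that does not. Then
$\Phi(x)\in\F\varphi_A(x)$ whenever $x\in B$, and whenever $x\notin M$ and
$\varphi_A(x)\ne0$. As $\theta>\delta$, the pair $(A,S)$ is linked. This
contradiction proves Step 1.

An element of $C(-B)^{r'}$ is determined by its values at any $4h$
coordinates outside $B$. So Step 1 has the following consequence.
\begin{quote}
$(**)$ Given $B$ and the positions of $\varphi_{B\cup S}$ at $4h$
coordinates, there are at most $q^{\eta h}$ possibilities for $S$ with
$(B\cup S,S)\in\mathcal F$.
\end{quote}

{\it Step 2. Fixing test coordinates and a subcode.}
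Delete from the list $\varphi_A$ all members of circuits of length at most
$4t$. By Lemma \ref{null}, what remains gives a set $Z_A\subseteq Z$ of
$q^{1-o(1)}$ points, any $4t$ of which are independent. By
Cauchy--Schwarz, the average of $|Z_A\cap Z_{A'}|$ over two members of
$\mathcal F$ is at least $q^{1-o(1)}$. So one of these sets, say $Z_0$,
meets $Z_A$ in $q^{1-o(1)}$ points for a proportion at least $q^{-o(1)}$
of $\mathcal F$. Average over sets $E$ of $(2t+7)h$ coordinates. For some
$E$, we keep a proportion at least $q^{-o(h)}$ of $\mathcal F$ by
requiring that $\varphi_A(x)$ be nonzero with position in $Z_0$ for all
$x\in E$. Call the resulting family $\mathcal F'$.

Choose at random a set $A_0$ of $k-r-2h$ coordinates, an $h$-subset $T$ of
$A_0$, and a $3h$-set $S$ disjoint from $A_0$. The pair
$((A_0\setminus T)\cup S,S)$ is uniformly distributed. Denote its map by
$\varphi_{T,S}$. By averaging we can fix $A_0$ so that there are at least
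$q^{(\eps-\delta)h-o(h)}$ sets $T$, each having at least
$q^{(3-\delta)h-o(h)}$ sets $S$ for which the pair lies in $\mathcal F'$.
From now on only these pairs $(T,S)$ are used.

\smallskip
{\it Step 3. Many differences lie in one subspace.}
For fixed $T$, the restriction of $\varphi_{T,S}$ to $T$ takes at most
$(q|Z|)^h\le q^{2h+o(h)}$ values. So $S$ has on average at least
$q^{(1-\delta)h-o(h)}$ partners $S'$ with the same restriction. By $(**)$,
for at most $2^{|E|}q^{\eta h}$ sets $S'$ do the positions of
$\varphi=\varphi_{T,S}$ and $\varphi'=\varphi_{T,S'}$ agree at $4h$
coordinates of $E$. Discard these. There remain at least
$q^{(4+\eps-3\delta)h-o(h)}$ triples $(T,S,S')$, and for each of them
$$
\varphi-\varphi'\in C(-A_0)^{r'} .
$$

At the cost of a factor $q^{o(h)}$ we may assume that, for one set
$E_1\subseteq E$ of size $(2t+3)h$, the positions of $\varphi$ and
$\varphi'$ differ everywhere on $E_1$. For each $x\in E_1$ colour the
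points of $Z_0$ red or blue at random. At the cost of a further factor
$4^{|E_1|}$, we may assume that $\varphi(x)$ is red and $\varphi'(x)$ is
blue for all triples and all $x\in E_1$.

Fix a set $J$ of $2h+r+g$ coordinates outside $A_0$. For each $x\in J$
record two points of $Z$ containing $\varphi(x)$ and $\varphi'(x)$. There
are at most $|Z|^{2|J|}\le q^{4h+o(h)}$ records. So some class
$\mathcal K$ of triples with one record satisfies
\begin{equation}\label{lower}
|\mathcal K|\ge q^{(\eps-3\delta)h-o(h)} .
\end{equation}
An element of $C(-A_0)^{r'}$ is determined by its values on $J$. Hence the
differences $\varphi-\varphi'$ from $\mathcal K$ lie in one subspace of
dimension at most $2|J|\le5h$.

\smallskip
{\it Step 4. A sum of $t$ differences nearly determines its terms.}
Take any $t$ triples $(T_i,S_i,S_i')$ in $\mathcal K$, with maps
$\varphi_i,\varphi_i'$. Choose $c_1,\dots,c_t\in\F$ so that, at every
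$x\in E_1\cup\bigcup T_i$, no subsum of $\sum c_i\varphi_i(x)$ or of
$\sum c_i\varphi_i'(x)$ vanishes unless all the vectors $\varphi_i(x)$,
respectively $\varphi'_i(x)$, in it vanish. This is possible because we
need only avoid a small number of proper subspaces of $\F^t$. Put
$$
\Psi=\sum c_i(\varphi_i-\varphi_i'),\qquad \Phi=\sum c_i\varphi_i .
$$
There are at most $q^{5h}$ possibilities for $\Psi$. We bound the number
of $t$-tuples of triples that give one of them.

For $x\in E_1$, the vector $\Psi(x)$ has a unique expression as a sum of
at most $2t$ nonzero vectors with distinct positions in $Z_0$. The points
that occur are exactly the positions of the $\varphi_i(x)$ and
$\varphi'_i(x)$, and the red part is $\Phi(x)$. Thus $\Psi$ determines
$\Phi$ on $E_1$. It also determines the positions of all the
$\varphi_i,\varphi_i'$ on $E_1$ up to $(2t)^{2t|E_1|}=q^{o(h)}$ choices.

Two candidates for $\Phi$ agree on $E_1$, and both vanish on at least
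$|A_0|-2th$ other coordinates, those of $A_0$ outside all their sets
$T_i$. This makes at least $k-r+h\ge k+g$ coordinates, so $\Psi$
determines $\Phi$. The support of $\Phi$ in $A_0$ has at most $th$
elements and contains all but fewer than $r+g$ elements of each $T_i$.
Hence the $T_i$ are determined up to $(2^{th}n^{r+g})^t=q^{o(h)}$ choices.
Now $(**)$ leaves at most $q^{\eta h}$ choices for each $S_i$ and each
$S_i'$. Therefore
$$
|\mathcal K|^t\le q^{5h+2t\eta h+o(h)} .
$$
With (\ref{lower}) this gives $\eps-3\delta\le5/t+2\eta\le\eps/2$, which
is false.
\end{proof}

\subsection{Functions with rational zeros}

We next prepare the facts about curves that will be used both to construct
the curve and to bound its genus.

\begin{prop}\label{split}
Let $\Delta\ge\log q$ be a small integer. Let $X$ have genus
$\gamma\le\Delta$, and let $V\subseteq L(D)$ have codimension
$\kappa\le\Delta$ and no base point. Suppose that $M=\deg D$ is small and
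$M\ge\Delta^4$. Let $Y$ be a set of $q^{1-o(1)}$ rational points, and let
$Y'$ be a uniform set. Then some $f\in V$ has zero divisor
$P_1+\dots+P_M$, where $P_1,\dots,P_{M-1}\in Y$ are distinct and
$P_M\in Y'$.
\end{prop}
\begin{proof}
Put $m=20\Delta$. Let $V^\perp$ be the annihilator of $V$ in $L(D)^*$, and
let $\Lambda$ be the span of its elements of height at most $3m$. Then
$\Lambda$ kills $L(D-\mathfrak m)$ for some nonzero effective divisor
$\mathfrak m$ of degree at most $61\Delta^2$. Remove the points of
$\mathfrak m$ from $Y$ and $Y'$. Choose disjoint subsets
$Y_1,\dots,Y_{M-1}$ of $Y$ with $q^{1-o(1)}$ points each, and put
$Y_M=Y'$. Choose $P_i\in Y_i$ uniformly and independently, and put
$\Sigma=\sum P_i$. For a function $u$ on $L(D)$ define
$$
I(u)=\frac{h_X}{q-1}\,\mathbb E\sum_{f:\ (f)+D=\Sigma}u(f).
$$
It suffices to prove that $I(1_V)>0$. If $\psi$ is a nontrivial additive
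character of $\F$, then
\begin{equation}\label{fourier}
I(1_V)=q^{-\kappa}\sum_{\lambda\in V^\perp}I(\psi\circ\lambda).
\end{equation}

{\it The terms with $\lambda\in\Lambda$.}
Suppose that $J$ ray class characters $\chi_j$ modulo $\mathfrak m$ have
average of absolute value at least $1/2$ on $Y_i$. For suitable
$\omega_j$ of modulus one, Cauchy--Schwarz and (\ref{charsum}) give
$$
\tfrac14J^2|Y_i|\le\sum_{P\in X(\F)}\Big|\sum_j\omega_j\chi_j(P)\Big|^2
\le2qJ+q^{1/2+o(1)}J^2 .
$$
So $J$ is small. Hence only a small number of nontrivial characters have
this property for some $i<M$. For each of them $|\mathbb E\chi(\Sigma)|$
is negligible, because $Y_M$ is uniform. For every other nontrivial
character $|\mathbb E\chi(\Sigma)|\le2^{1-M}$, and there are at most
$q^{63\Delta^2}$ characters. Thus
$\sum_{\chi\ne1}|\mathbb E\chi(\Sigma)|=o(1)$, and all ray classes of
degree $M$ have the same probability up to a factor $1+o(1)$.

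Identify $L(D)/L(D-\mathfrak m)$ with the ring $O_{\mathfrak m}$ of
functions on $\mathfrak m$. The ray classes above the class of $D$
correspond to $O_{\mathfrak m}^*/\F^*$, and the class of $(f)+D$
corresponds to the residue of $f$. Let $V_0\supseteq V$ be the common
kernel of $\Lambda$. It has no base point, so all but a proportion
$\deg\mathfrak m/q$ of its residues are units. It follows that
$I(1_{V_0})\ge(1-o(1))q^{-\dim\Lambda}$. So $\Lambda$ contributes at least
$(1-o(1))q^{-\kappa}$ to (\ref{fourier}).

\smallskip
{\it The other terms.}
It remains to show that $I(\psi\circ\lambda)=O(q^{-5\Delta})$ when
$\lambda$ has height greater than $3m$. Write
$\Sigma=\Sigma_1+\Sigma_2+\Sigma_3$, using the first $m$ points, the next
$2m$ points, and the rest. Call $\Sigma_3$ {\it bad} if $\lambda$ kills
$L(D-\Sigma_3-Q)$ for some effective $Q$ of degree $m$.

Fix $Q$ and the class $\cL_3$ of $\Sigma_3$. There are at most
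$h_X^2q^{m+1}$ choices. The bundle $\cL_4=\mathcal O(D-Q)\cL_3^{-1}$ has
degree $2m$, and $\lambda$ has height greater than $2m$ on $L(D-Q)$. By
Lemma \ref{kron}, a bad $\Sigma_3$ of this type is the zero divisor of a
section in a fixed subspace of $H^0(\cL_3)$ of codimension at least
$2m-\gamma$. Impose on this subspace the vanishing at the points of
$\Sigma_3$, one at a time. For a nonzero section to survive, the dimension
must fail to drop at least $2m-\gamma$ times. Each failure has conditional
probability at most $M/\min|Y_i|$. Hence $\Sigma_3$ is bad with
probability at most
$$
h_X^2q^{m+1}\big(M^2/\min|Y_i|\big)^{2m-\gamma}.
$$
Bad divisors therefore contribute at most
$q^{-m+7\gamma+1+o(m)}\le q^{-5\Delta}$ to $|I(\psi\circ\lambda)|$.

Now fix a $\Sigma_3$ that is not bad, and fix the class $\cL_1$ of
$\Sigma_1$. Only the class $\cL_2=\mathcal O(D-\Sigma_3)\cL_1^{-1}$ of
$\Sigma_2$ contributes. By Lemma \ref{kron}, the form $\lambda(f_1f_2)$
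has rank at least $m-\gamma$. The dimensions of $H^0(\cL_1)$ and
$H^0(\cL_2)$ add up to at most $3m+2$. By Cauchy--Schwarz and
orthogonality, the sum of $\psi(\lambda(f_1f_2))$ over any product of
subsets of these spaces is at most $q^{3m+2-(m-\gamma)/2}$ in absolute
value. Apply this to the sections whose zero divisors are possible values
of $\Sigma_1$ and $\Sigma_2$. Each $f$ arises from $q-1$ pairs
$(f_1,f_2)$, and every value of $(\Sigma_1,\Sigma_2)$ has the same
probability $q^{-3m+o(m)}$. After summing over $\cL_1$, the contribution
is at most
$$
\frac{h_X^2}{(q-1)^2}\,q^{2-(m-\gamma)/2+o(m)}\le q^{-5\Delta}.
$$
This completes the proof.
\end{proof}

\begin{cor}\label{global}
Let $X$ have small genus, and let $V\subseteq L(D)$ have small codimension
and no base point. Suppose that $Y\subseteq X(\F)$ misses only a
negligible proportion of $X(\F)$, and that
$q^{\eps/2}\le\deg D\le|Y|-q^{1-o(1)}$. Then some $f\in V$ has $\deg D$
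distinct zeros in $Y$.
\end{cor}
\begin{proof}
Choose a small integer $\Delta$ exceeding $\log q$, the genus and the
codimension. Reserve disjoint sets $Y',Y''\subseteq Y$ of size
$\lfloor(|Y|-\deg D)/3\rfloor$, with $Y'$ uniform. While
$\deg D>\Delta^4$, choose an unused point $P$ of $Y$ outside $Y'\cup Y''$
and replace $(V,D)$ by $(V\cap L(D-P),D-P)$. This preserves the
codimension, and by Lemma \ref{genpos} we can choose $P$ so that no base
point appears. Finish by applying Proposition \ref{split} to $Y''$ and $Y'$.
\end{proof}

\begin{lem}\label{off}
Let $V\subseteq L(D)$ have codimension $\kappa$ and no base point, with
$\deg D\ge2\gamma+(g+3)(\kappa+g+2)$. Let an admissible list of
functionals on $V$ be given. Suppose that every subspace of codimension at
most $g+2$ in $V$, without base points in $L(D)$, contains a nonzero
element killed by at least $\deg D-1$ members of the list that lie on $X$.
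Then $O((g+1)^2(\kappa+g+1))$ members do not lie on $X$.
\end{lem}
\begin{proof}
Call a set of members not lying on $X$ {\it clean} if its span over
$\overline\F$ contains no $\ev_Q$. This means that its common kernel has
no base point. No clean set has $g+2$ members, since
$(\deg D-1)+(g+2)\ge\dim V+g$.

Take a maximal clean set $E$, with common kernel $V_E$. Every other member
$\lambda$ not on $X$ is, modulo the span of $E$, a nonzero multiple of
some $\ev_{Q(\lambda)}$. By Lemma \ref{null}, each point occurs as
$Q(\lambda)$ at most $2g+2$ times. Apply Lemma \ref{genpos} to $V_E$ with
$j=g+3$. If the conclusion fails, there are members
$\lambda_1,\dots,\lambda_{g+2}$ whose points $Q_i$ are distinct and lie
outside the exceptional set of that lemma.

These members do not form a clean set, so $\sum c_i\lambda_i=\ev_Q$ for
some $Q$. Restrict this relation to $V_E$. No $\ev_{Q_i}$ lies in a
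circuit of length at most $g+3$ of evaluations on $V_E$. So $Q=Q_i$ for
some $i$, and $c_j=0$ for $j\ne i$. Then $\lambda_i$ lies on $X$, a
contradiction.
\end{proof}

\subsection{Construction of the curve}

\begin{lem}\label{mult}
Let $\Omega$ be a set of $q^{1-o(1)}$ elements, and let
$y=(y_1,\dots,y_t):\Omega\to\F^t$ have small fibres. Let $V$ be a space of
functions on $\Omega$, of small dimension $R$, whose nonzero elements have
a small number of zeros. Suppose that $V_0\subseteq V$ has codimension at
most $u$, that $y_iV_0\subseteq V$ for all $i$, and that $R>u^2$. Then
some geometrically irreducible curve $\Gamma\subseteq\mathbb A^t$ over
$\F$, of degree at most $R^2$, contains $q^{1-o(1)}$ points of $y(\Omega)$.
\end{lem}
\begin{proof}
Extend scalars to $\mathbb K=\F(\alpha_{ji})$, where the $\alpha_{ji}$
$(j=1,2;\ i\le t)$ are indeterminates. Put $\xi_j=\sum_i\alpha_{ji}y_i$.
In $V\otimes\mathbb K(s_1,s_2)$ let $N$ be the span of the vectors
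$w\otimes s_j-(\xi_jw)\otimes1$, for $w\in V_0$ and $j=1,2$.

Suppose that $V\cap N=0$. Choosing a basis of the quotient and clearing
denominators, we embed $V$ in a free $\mathbb K[s_1,s_2]$-module so that
$s_jV_0\subseteq V$. Consider the $R$ leading monomials of $V$ for a
monomial order. Group them into rows, whose members differ by powers of
$s_1$, and into columns, whose members differ by powers of $s_2$. The last
member of a row or column is not a leading monomial of $V_0$. So there are
at most $u$ rows and $u$ columns, and $R\le u^2$, a contradiction.

Hence $N$ contains some nonzero $w\in V$. By Cramer's rule there is a
nonzero $p(s_1,s_2)$ of degree at most $R$ such that $w\otimes p$ is a
polynomial combination of the generators of $N$. Evaluation at
$z\in\Omega$ gives $p(\xi_1(z),\xi_2(z))w(z)=0$. Clear denominators and
pass to a factor. We obtain an irreducible $p\in\F[\alpha,s_1,s_2]$, of
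degree at most $R$ in $(s_1,s_2)$, that vanishes at $(\xi_1,\xi_2)$ for
$q^{1-o(1)}$ points $y\in y(\Omega)$. Distinct $y$ give distinct
$(\xi_1,\xi_2)$. Differentiating with respect to $\alpha_{ji}$, we find
that at these points
$$
\frac{\partial p}{\partial\alpha_{ji}}+y_i\frac{\partial p}{\partial s_j}=0 .
$$
A nonzero partial derivative of $p$ is coprime to $p$, so by B\'ezout's
theorem it vanishes at no more than $R^2$ of the points. Since $p$ is
irreducible and $\F$ is perfect, some partial derivative is nonzero. The
displayed relation then shows that $\partial p/\partial s_j\ne0$ for some
$j$.

Thus all but $R^2$ of our points $y$ lie in the image of the plane curve
$p=0$ under a rational map of degree at most $R$. One geometric component
$\Gamma$ of the closure of this image contains $q^{1-o(1)}$ of them, and
its degree is at most $R^2$. It has more than $R^4$ points over $\F$. By
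B\'ezout's theorem it is fixed by every automorphism of
$\overline{\mathbb K}$ over $\F$, so it is defined over $\F$.
\end{proof}

Put $\beta=kq^{-\delta/8}$. Given a linear embedding $\iota$ of a subcode
in $\F(X)$, we regard the coordinates as functionals on its image.

\begin{prop}\label{model}
Let $B_0$ be a set of at most $(g+1)\beta$ coordinates. There are a set
$B$ of at most $\beta$ coordinates, disjoint from $B_0$, a curve $X$ of
small genus, and a linear embedding $\iota:C(-B)\to\F(X)$ with the
following properties. The image has degree at most $k-|B|+q^{o(1)}$, and
all but a small number of the coordinates outside $B$ lie on $X$, at
distinct rational points.
\end{prop}
\begin{proof}
In Steps 1--3 we work in the code punctured on $B_0$, which still
satisfies (\ref{standing}).

\smallskip
{\it Step 1. Approximate multiplication rules.}
Call a set of $k-r$ coordinates {\it regular} if a proportion at most
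$q^{-\delta h/2}$ of its $3h$-subsets give unlinked pairs. By
Proposition \ref{linked}, all but a proportion $q^{-\delta h/2}$ of the
sets are regular. For a set $A$ of $k-r+1$ coordinates, let $A^*$ consist
of those $a\in A$ for which $A\setminus\{a\}$ is regular and some word
$e_a\in C(-(A\setminus\{a\}))$ has $e_a(a)=1$. Given $A\setminus\{a\}$,
the last condition fails for fewer than $r+g$ choices of $a$. So we can
fix $A$ with $|A\setminus A^*|\le kq^{-1/2}$.

For $P\subseteq A^*$ put
$$
C_P=C(-(A\setminus P))=C_\emptyset\oplus\langle e_a:a\in P\rangle .
$$
Choose a nonzero $v\in C_\emptyset$, let $\Omega$ be its support, and
rescale the coordinates so that $v=1$ on $\Omega$. We regard words as
functions on $\Omega$. If $|P|$ is small, a nonzero word of $C_P$ has a
small number of zeros in $\Omega$. Write $f\approx f'$ if two functions
differ at no more than $q^{1-\delta+o(1)}$ elements of $\Omega$.

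We claim the following. Given $b\in A^*$ and $A'\subseteq A^*$, there is a
set $S$ with $b\in S\subseteq A'\cup\{b\}$ and $|S|\le3h$, such that all
but at most $2kq^{-\delta/7}$ elements $a\in A'$ have this property: for
every $y\in C_{\{b\}}$,
\begin{equation}\label{rule}
(y-y_a)e_a\approx u+yu'\quad\text{for some }y_a\in\F
\text{ and }u,u'\in C_S .
\end{equation}
Note that (\ref{rule}) is trivial for $a\in S$.

Let $\varphi=\varphi_{A\setminus\{b\}}$, a basis of $C_{\{b\}}$. Say that
$a\notin S$ {\it depends on} $S$ if some $\Phi\in(C_{S\cup\{a\}})^{r'}$
with $\Phi(a)\ne0$ satisfies (\ref{link}) for $\varphi$. Suppose that for
every $S$ as in the claim, more than $kq^{-\delta/7}$ elements of
$A'\setminus S$ do not depend on $S$. Then there are more than
$(kq^{-\delta/7})^{3h}$ sequences of length $3h$ in which no term depends
on the set consisting of $b$ and the earlier terms. The set of terms of
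such a sequence gives an unlinked pair, as one sees from the last term at
which $\Phi$ would be nonzero. Since $3/7<1/2$, this contradicts
regularity. So for some $S$, all but at most $kq^{-\delta/7}$ elements of
$A'\setminus S$ depend on $S$.

For such an $a$, sending the basis $\varphi$ to $\Phi$ defines a linear
map $\Phi^a:C_{\{b\}}\to C_{S\cup\{a\}}$ with
$\Phi^a(y)\approx y\,\Phi^a(1)$. Its image is not contained in $C_S$. At
most $\dim C_S$ of these $a$ have $\Phi^a(1)\in C_S$. Otherwise there
would be a nontrivial relation $\sum c_a\Phi^a(1)=0$ with a small number
of terms. It would give $\sum c_a\Phi^a(y)\approx0$, hence
$\sum c_a\Phi^a(y)=0$, for all $y$, and this fails at any coordinate $a$
with $c_a\ne0$. For the remaining $a$, scale $\Phi^a$ so that
$\Phi^a(1)=e_a-u'$ and write $\Phi^a(y)=y_ae_a+u$, with $u,u'\in C_S$.
This gives (\ref{rule}) and proves the claim.

Apply the claim with any $b_0\in A^*$ and with $A'=A^*$. Let $S$ be the
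resulting set, and let $A_1\supseteq S$ be the set of $a\in A^*$ that
satisfy (\ref{rule}). Apply the claim again to each $b\in S$, with
$A'=A_1$, and let $S'$ be the union of the resulting sets. Choose a basis
$1,y_1,\dots,y_t$ of $C_S$ with each $y_i$ in some $C_{\{b\}}$, $b\in S$.
Let $P^*$ be the set of $a\in A_1$ for which
\begin{equation}\label{rule2}
(y_i-y_{i,a})e_a\approx u_{i,a}+y_iu'_{i,a}\qquad(1\le i\le t)
\end{equation}
with $y_{i,a}\in\F$ and $u_{i,a},u'_{i,a}\in C_{S'}$. Then $|S'|$ is
small, $S\subseteq S'\subseteq P^*$, and $B=A\setminus P^*$ has at most
$\beta$ elements. Also $C(-B)=C_{P^*}$.

\smallskip
{\it Step 2. The curve and the map $\iota$.}
Put $u=2t\dim C_{S'}$, and let $V$ be spanned by $u^2+1$ of the $e_a$ with
$a\in P^*$. Remove from $\Omega$ the negligible proportion of elements
where one of their relations (\ref{rule2}) fails. The combinations
$\sum c_ae_a$ with $\sum c_au_{i,a}=\sum c_au'_{i,a}=0$ for all $i$ form a
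subspace $V_0$ of codimension at most $u$, and $y_iV_0\subseteq V$.
Lemma \ref{mult} gives a curve $\Gamma$ of small degree. Let $X$ be its
smooth projective model. Both its genus and the number of singular points
of $\Gamma$ are small. There is a set $\Omega_1\subseteq\Omega$ of
$q^{1-o(1)}$ coordinates that $y$ maps injectively to smooth points of
$\Gamma$. We identify $\Omega_1$ with a subset of $X(\F)$.

Every word of $C_S$ is an affine function of $y$, so it defines a rational
function on $X$ of small degree. Use (\ref{rule}) with a nonconstant
$y\in C_{\{b_0\}}$. It shows that each $e_a$ with $a\in P^*$ agrees with a
rational function of small degree on all but a negligible proportion of
$\Omega_1$. Such a function is unique. Extending linearly, we obtain
$\iota:C_{P^*}\to\F(X)$. If $|P|$ is small, every $w\in C_P$ agrees with
$\iota(w)$ outside one negligible proportion of $\Omega_1$. In particular
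$\iota$ is injective on $C_P$, and (\ref{rule2}) becomes an identity in
$\F(X)$.

\smallskip
{\it Step 3. The poles.}
Choose an effective divisor $D_0$ of small degree that bounds the poles of
all functions in $\iota(C_{S'})$ and in each $y_i\,\iota(C_{S'})$. By
(\ref{rule2}), the poles of $\iota(e_a)$ are bounded by $D_0$ plus the
greatest common divisor of the divisors of zeros of the functions
$y_i-y_{i,a}$. This common divisor is zero if $(y_{i,a})_i\notin\Gamma$,
and it is one rational point if $(y_{i,a})_i$ is a smooth point of
$\Gamma$. The singular points give a small number of divisors of small
degree, and we add these to $D_0$. So the least effective $G_a$ with
$\iota(e_a)\in L(D_0+G_a)$ is zero or a rational point. This proves the
bound on the degree.

Suppose that $|P|$ is small and that the $G_a$ with $a\in P$ take $j$
nonzero values. Injectivity on $C_P$ gives $|P|\le\deg D_0+j+1$. It
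follows that, for all but a small number of $a\in P^*$, the divisor $G_a$
is nonzero and differs from all the others. For such an $a$, evaluation at
$G_a$ kills $\iota(C_\emptyset)$ and every $\iota(e_{a'})$ with $a'\ne a$,
but not $\iota(e_a)$. So it is a nonzero multiple of the coordinate $a$.
A word in the kernel of $\iota$ therefore lies in some $C_P$ with $|P|$
small, and $\iota$ is injective.

\smallskip
{\it Step 4. The coordinates outside $A$.}
Restore $B_0$. Ignore the small number of zeros of $v$ outside $A$, and
scale all other coordinates outside $A$ so that $v=1$. Let
$S\subseteq P\subseteq P^*$ with $|P|$ small. The space $\iota(C_P)$ has
codimension at most $\deg D_0+1$ in the Riemann--Roch space of its
divisor. Let $\Delta$ be a small integer exceeding $\log q$, the genus and
$\deg D_0+g+3$, and suppose that $|P|\ge\Delta^4$. Apply
Proposition \ref{split} with $Y'=X(\F)$ and with $Y$ the part of
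$\Omega_1$ on which all words of $C_P$ agree with their images. It
verifies the hypothesis of Lemma \ref{off}. So $O(\Delta^3)$ coordinates
outside $A$ fail to lie on $X$ for $\iota(C_P)$. This bound does not
depend on $P$.

Consequently only $O(\Delta^3)$ coordinates outside $A$ fail to lie on $X$
for at least one of the spaces $\iota(C_{S\cup\{a\}})$, $a\in P^*$.
Indeed, if there were more, we could select just too many of them and put
one offending $a$ for each into $P$. Let $z$ be any other coordinate for
which $y(z)$ is not a singular point of $\Gamma$. By (\ref{on}), for each
$a$ it lies at a point of $X$ above $y(z)$. This point is unique and
rational, so $z$ lies there for the whole of $\iota(C_{P^*})$. Finally, by
Lemma \ref{null}, at most $2g$ coordinates share their point with another.
\end{proof}

We now remove the shortening by joining two such embeddings.

\begin{prop}\label{glue}
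There are a curve $X$ of small genus and a linear embedding
$\iota:C\to\F(X)$, whose image has degree at most $k+q^{o(1)}$, such that
all but at most $3\beta$ coordinates lie on $X$, at distinct rational
points.
\end{prop}
\begin{proof}
Proposition \ref{model} with $B_0=\emptyset$ gives $(B_1,X_1,\iota_1)$.
Starting from $B_1$, repeatedly add at most $\beta$ coordinates so as to
raise the nullity. By Lemma \ref{null} this stops after at most $g$ steps,
at a set $B_0$. Apply the proposition again to get $(B_2,X_2,\iota_2)$.
The coordinates in $B_2$ are independent modulo the span of $B_0$, so
$$
C=C(-B_1)+C(-B_2).
$$
Put $C'=C(-(B_1\cup B_2))$. Write $\pi_i(z)$ for the point of $X_i$ that
the proposition assigns to $z$.

There is a small integer $\Delta$ such that $\iota_i(C(-G))$ has degree at
most $k-|G|+\Delta$ whenever $G\supseteq B_i$ and $|G|<k$. This holds
because almost all coordinates in $G\setminus B_i$ impose zeros at
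distinct points. Choose $G\supseteq B_1\cup B_2$ with $|G|=k-\Delta-3$.
Then each $\iota_i(C(-G))$ has degree less than $2(\dim C(-G)-1)$. A
nondegenerate curve in $\mathbb P^j$ has degree at least $j$, so both maps
$X_i\to\mathbb P(C(-G)^*)$ are birational onto their images. These images
have small degree, and the coordinates outside $G$ give $q^{1-o(1)}$
common points. Hence the images coincide. We may identify $X_1=X_2=X$ and
multiply $\iota_2$ by a function so that $\iota_1=\iota_2$ on $C(-G)$.
Moreover $\pi_1(z)=\pi_2(z)$ for $q^{1-o(1)}$ coordinates $z\notin G$.

The restriction of $C'$ to $G\setminus(B_1\cup B_2)$ has codimension at
most $g$. So $C'$ is spanned by words $w$ with at most $g+1$ nonzero
entries in $G$. Fix a nonzero $v\in C(-G)$. For such a $w$, the two
functions $\iota_i(w)/\iota_i(v)$ have small degree, and by (\ref{on})
they agree at $q^{1-o(1)}$ points. Thus $\iota_1=\iota_2$ on $C'$, and the
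two maps extend to a linear map $\iota$ on $C$.

Let $D_i$ be the divisor of the image of $\iota_i$. Then
$\iota(C)\subseteq L(\max(D_1,D_2))$ and
$\iota(C')\subseteq L(\min(D_1,D_2))$. The second inclusion gives
$\deg\min(D_1,D_2)\ge k-|B_1|-|B_2|-1$. Hence
$\deg\max(D_1,D_2)\le k+q^{o(1)}$.

The space $\iota(C')$ has small codimension in the Riemann--Roch space of
its divisor. By Lemmas \ref{null} and \ref{genpos}, all but a small number
of the coordinates $z\notin B_1\cup B_2$ are nonzero on $C'$ and have
$\pi_1(z)=\pi_2(z)$. For such a $z$, take $v\in C'$ with $v(z)\ne0$. Then
$w(z)/v(z)=(\iota w/\iota v)(\pi_1(z))$ for $w$ in either summand of $C$,
and so for all $w\in C$. There are at least $n-3\beta\ge k+g$ such
coordinates. Hence $\iota$ is injective, and they lie on $X$.
\end{proof}

\subsection{The main theorems}\label{final}

\begin{Theorem}\label{structure}
There is an absolute constant $K_0$ such that for every $0<\eps<1$ there
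are $c>0$ and $q_0$ with the following property. Let $q\ge q_0$, and let
$C$ have length $n\ge q$, have defect at most $g$, and satisfy
$(\ref{hyp})$. After deleting at most $K_0(g+1)^3$ coordinates, $C$ is a
subcode of codimension at most $g-\gamma$ in an algebraic geometry code of
some genus $\gamma\le g$. If $\gamma=g$, then $C$ itself is an algebraic
geometry code.
\end{Theorem}
\begin{proof}
If the theorem fails for some $\eps$, there is a sequence of
counterexamples with $q\to\infty$, $k\ge q^\eps$, $d\ge q^{1-o(1)}$ and
$g$ small. Suppose first that $n\le2q$.

Use Proposition \ref{glue} to identify $C$ with a space $V\subseteq L(D)$
without base points, on a curve $X$ of small genus $\gamma$. Its
codimension $\kappa$ is small, and $\deg D=k+\kappa+\gamma-1$. Let $Y$ be
the set of at least $n-3\beta$ rational points given by the proposition.
Since $n\ge q$ and $|X(\F)|\le q+q^{1/2+o(1)}$, the set $Y$ misses a
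negligible proportion of $X(\F)$. Also $|Y|-\deg D\ge q^{1-o(1)}$. So
Corollary \ref{global} applies to $V$, and to each of its subspaces of
small codimension without base points. In particular some nonzero word has
$\deg D$ zeros. Hence
$$
\kappa+\gamma\le g .
$$

By Lemma \ref{off}, $O((g+1)^3)$ coordinates do not lie on $X$. If a
coordinate lies at a nonrational point $Q$, then $V$ does not separate $Q$
from its conjugates. By Lemmas \ref{genpos} and \ref{null} there are at
most $2\kappa(g+1)$ such coordinates, and at most $2g$ coordinates share
their point with another. Deleting all these proves the first assertion,
with an absolute constant $K_0$.

Let $\gamma=g$. Then $V=L(D)$ and $\deg D=k+g-1$. If a coordinate does not
lie on $X$, its kernel has no base point, and Corollary \ref{global} gives
a nonzero word with $\deg D+1=k+g$ zeros. So all coordinates lie on $X$.
Their points are rational, because $L(D)$ separates points. If two
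coordinates lie at the same point $P$, the corollary applied to $L(D-P)$
and $Y\setminus\{P\}$ again gives $k+g$ zeros. Thus $C$ is an algebraic
geometry code. So the sequence contains no counterexamples with $n\le2q$
and $q$ large.

If $n>2q$, shorten or puncture one coordinate at a time until the length
is $2q$, shortening when $k\ge d$ and puncturing otherwise. This does not
increase the defect, and the resulting code satisfies (\ref{standing}).
What we have proved then gives $2q\le q+1+2g\sqrt q+K_0(g+1)^3$, which is
false for large $q$.
\end{proof}

From now on take $c$ as in Theorem \ref{structure}, with $c<1/6$.

\begin{Theorem}\label{weil}
For large $q$, every code of defect at most $g$ that satisfies
$(\ref{hyp})$ has $n\le q+1+g\lfloor2\sqrt q\rfloor$.
\end{Theorem}
\begin{proof}
We may assume that $n\ge q$. By Theorem \ref{structure},
\begin{equation}\label{alt}
n\le N_q(g),\qquad\text{or}\qquad
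n\le N_q(\gamma)+K_0(g+1)^3\ \text{ for some }\gamma<g .
\end{equation}
Now use $N_q(\gamma)\le q+1+\gamma\lfloor2\sqrt q\rfloor$ \cite{Sti} and
$K_0(g+1)^3\le\lfloor2\sqrt q\rfloor$.
\end{proof}

\begin{Theorem}\label{exact}
Fix $g\ge1$ and $\eps$. Let $q$ be large and $q^\eps\le k\le q-q^{1-c}$.
The maximum length of a linear code over $\F_q$ of dimension $k$ and
defect at most $g$ is $N_q(g)$. If $N_q(g-1)<n\le N_q(g)$, then the
largest minimum distance of an $[n,k]$ linear code, and also of an $[n,k]$
LCD code, is $n-k+1-g$.
\end{Theorem}
\begin{proof}
For fixed $g\ge1$ and large $q$ one has
$$
N_q(g)\ge q+1+(2g-1)\sqrt q .
$$
This is \cite[Corollary 2.3]{BHLR} for $g\ge2$, and follows from
\cite{Wat} for $g=1$. A code of defect at most $g$ and length $n>N_q(g)$
would have $d\ge q-k\ge q^{1-c}$. Then (\ref{alt}) would give
$n\le q+1+(2g-2)\sqrt q+K_0(g+1)^3<N_q(g)$. So no such code exists. The
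same conclusion holds for $g=0$, where only the first case of (\ref{alt})
occurs.

Conversely, let $q+1<n\le N_q(g)$. Choose $n$ rational points and a
divisor of degree $k+g-1$ on a curve of genus $g$. The algebraic geometry
code has dimension $k$ and distance at least $n-k+1-g$. If $n>N_q(g-1)$,
no linear code has larger distance, by the first paragraph applied to
$g-1$. Finally, for $q>3$ every linear code is monomially equivalent to an
LCD code \cite{CMTQP}.
\end{proof}

\begin{Theorem}\label{nmds}
Fix $\eps$ and let $q$ be large. A near-MDS code over $\F_q$ with
$\min(k,n-k)\ge q^\eps$ has $n\le N_q(1)$. If $n>q+1+8K_0$, it is an
algebraic geometry code on an elliptic curve.
\end{Theorem}
\begin{proof}
Since $N_q(1)\ge q+1+\sqrt q$, it suffices to prove the second statement.
Duality preserves both near-MDS codes and elliptic codes, so we may assume
that $k\le n/2$. Then $d=n-k\ge q/2$, and Theorem \ref{structure} applies
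with $g=1$. The case $\gamma=0$ would give $n\le q+1+8K_0$. Hence
$\gamma=1$, and the code is elliptic.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AZ} T.~L.~Alderson and Z.~Zhang, Projective systems and bounds on
the length of codes of non-zero defect, arXiv:2504.19325.
\bibitem{Ball} S.~Ball, On sets of vectors of a finite vector space in
which every subset of basis size is a basis, J. Eur. Math. Soc. 14 (2012).
\bibitem{BMS} J.~Balogh, R.~Morris and W.~Samotij, Independent sets in
hypergraphs, J. Amer. Math. Soc. 28 (2015).
\bibitem{BHLR} J.~Bergstr\"om, E.~W.~Howe, E.~Lorenzo Garc\'ia and
C.~Ritzenthaler, Lower bounds on the maximal number of rational points on
curves over finite fields, arXiv:2204.08551.
\bibitem{dB} M.~A.~de Boer, Almost MDS codes, Des. Codes Cryptogr. 9 (1996).
\bibitem{BC} J.~L.~Burchnall and T.~W.~Chaundy, Commutative ordinary
differential operators, Proc. London Math. Soc. 21 (1923).
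\bibitem{CMTQP} C.~Carlet, S.~Mesnager, C.~Tang, Y.~Qi and R.~Pellikaan,
Linear codes over $\F_q$ are equivalent to LCD codes for $q>3$, IEEE
Trans. Inf. Theory 64 (2018).
\bibitem{CH} B.~Chen and J.~Huang, On the MDS conjecture in even
characteristic, arXiv:2610.28208.
\bibitem{CL} B.~Chen and H.~Liu, New constructions of MDS codes with
complementary duals, IEEE Trans. Inf. Theory 64 (2018).
\bibitem{CW} Q.~Cheng and D.~Wan, On the list and bounded distance
decodability of Reed--Solomon codes, SIAM J. Comput. 37 (2007).
\bibitem{CGFS} F.~Chung, R.~Graham, P.~Frankl and J.~Shearer, Some
intersection theorems for ordered sets and graphs, J. Combin. Theory
Ser. A 43 (1986).
\bibitem{DL} S.~Dodunekov and I.~Landjev, On near-MDS codes, J. Geom. 54
(1995).
\bibitem{DH} L.~Duan and D.~Han, On the maximum length of MDS and NMDS
algebraic geometry codes, arXiv:2611.36997.
\bibitem{FW} A.~Faldum and W.~Willems, Codes of small defect, Des. Codes
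Cryptogr. 10 (1997).
\bibitem{FKNP} K.~Frankston, J.~Kahn, B.~Narayanan and J.~Park, Thresholds
versus fractional expectation-thresholds, Ann. of Math. 194 (2021).
\bibitem{HD} D.~Han and L.~Duan, Arcs of size $q+1$ in odd characteristic,
arXiv:2612.37589.
\bibitem{Jin} L.~Jin, Construction of MDS codes with complementary duals,
IEEE Trans. Inf. Theory 63 (2017).
\bibitem{LR} I.~Landjev and A.~Rousseva, The main conjecture for near-MDS
codes, Workshop on Coding and Cryptography, 2015.
\bibitem{Massey} J.~L.~Massey, Linear codes with complementary duals,
Discrete Math. 106/107 (1992).
\bibitem{RT} P.~Raghavendra and N.~Tan, Approximating CSPs with global
cardinality constraints using SDP hierarchies, Proc. SODA 2012.
\bibitem{Ravi} M.~S.~Ravi, Determinantal equations for secant varieties of
curves, Comm. Algebra 22 (1994).
\bibitem{RW} O.~Roche-Newton and A.~Warren, Arcs in $\F_q^2$, European J.
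Combin. 103 (2022).
\bibitem{Ros} M.~Rosen, Number Theory in Function Fields, Springer, 2002.
\bibitem{ST} D.~Saxton and A.~Thomason, Hypergraph containers, Invent.
Math. 201 (2015).
\bibitem{Sti} H.~Stichtenoth, Algebraic Function Fields and Codes, 2nd
ed., Springer, 2009.
\bibitem{Wat} W.~C.~Waterhouse, Abelian varieties over finite fields, Ann.
Sci. \'Ecole Norm. Sup. 2 (1969).
\bibitem{Two} Arcs of size $q+1$ in characteristic two, preprint,
arXiv:2612.37627.
\bibitem{Five} MDS conjecture in characteristic at least five, preprint,
arXiv:2612.20692.
\bibitem{Lin} The linear MDS conjecture, preprint, arXiv:2612.43509.
\end{thebibliography}

\end{document}
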